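\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{remark}{\sc Remark}
\newtheorem{definition}{\sc Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Of}{\Omega^f}
\newcommand{\Os}{\Omega^s}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\X}{\mathbb X}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\Bo}{\mathring B^{1/2}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\title[An elastic solid in a viscous fluid at critical regularity]
{On the motion of an elastic solid in an incompressible viscous fluid at critical regularity}
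\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free interface problem of Coutand and Shkoller, in which a linearly elastic solid moves in a three-dimensional Navier--Stokes fluid. We prove local existence, uniqueness and Lipschitz dependence on the data for initial velocities in the scale-invariant space $B^{1/2}_{2,1}$ in both phases. The geometry is any smooth one, and no compatibility condition is imposed on the interface. This covers $H^s$ for every $s>1/2$. Earlier results required $H^2\times H^{9/8}$ for a curved interface and $H^{3/2+\epsilon}\times H^{1+\epsilon}$ for a flat one.

The result is sharp in each phase: smooth data tending to zero in $H^{1/2}$ can turn the normal to the interface through a fixed angle in an arbitrarily short time.
\end{abstract}

\maketitle

\section{Introduction}

How rough can the initial velocity be if the motion of an elastic body in a viscous incompressible fluid is to be well defined? For the Navier--Stokes equations alone, the threshold among Sobolev spaces is the exponent $1/2$ of Fujita and Kato \cite{FK}. The coupled problem has a hyperbolic phase, and an interface whose slope is not controlled by the energy, and the known results lie at least one derivative above that threshold.

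Coutand and Shkoller \cite{CS1} proved the first existence theorem. It assumes that the initial velocity is in $H^5$ in the fluid and in $H^2$ in the solid, together with several compatibility conditions. Their uniqueness theorem assumes $H^7\times H^4$ and further conditions on the data and the force. They treated quasilinear elasticity in \cite{CS2}.

Kukavica and Tuffaha \cite{KT1,KT2} lowered the regularity by means of the hidden trace regularity of \cite{LLT}. For a flat periodic interface, Raymond and Vanninathan \cite{RV} reached $H^{3/2+\epsilon}\times H^{1+\epsilon+\delta}$. Kukavica, Li and Tuffaha \cite{KLT} then obtained $H^{3/2+\epsilon}\times H^{1+\epsilon}$, with the wave equation in the solid, and suggested that this is the least regularity for which the cofactor matrix of the flow stays bounded. For a general interface, the best result known to us is that of Boulakia, Guerrero and Takahashi \cite{BGT}, with data in $H^2\times H^{9/8}$. See also \cite{Ma} for a fluid-filled solid, and \cite{Co} for global solutions near equilibrium with the wave equation in the solid.

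We show that the threshold is $1/2$ in both phases. The problem is well posed in $B^{1/2}_{2,1}$, and the interface does not depend continuously in $C^1$ on data in any larger space $B^{1/2}_{2,r}$, $r>1$.

The setting is as follows. The container $\Omega\subset\R^3$ is a smooth bounded domain. The solid initially occupies a nonempty smooth open set $\Os$ with $\overline{\Os}\subset\Omega$, and the fluid occupies $\Of=\Omega\setminus\overline{\Os}$. Neither set need be connected. We put $\Gamma=\partial\Os$ and let $N$ be the unit normal pointing into the solid. The fluid velocity $u$, the pressure $p$ and the elastic displacement $w$ satisfy
\begin{alignat*}{2}
&u_t+(u\cdot\nabla)u=\dv\TT(u,p)+f,\quad \dv u=0&\qquad&\text{in }\Of(t),\\
&w_{tt}=Lw+f,\quad Lw=\dv\sigma(w)&&\text{in }\Os,
\end{alignat*}
where $\Def u=\nabla u+\nabla u^T$, the constants $\nu,\lambda,\mu$ are positive, and
\[
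\TT(u,p)=\nu\Def u-p\,\mathrm I,\qquad \sigma(w)=\lambda(\dv w)\mathrm I+\mu\Def w .
\]
Displacements and tractions agree on the interface, and $u=0$ on $\partial\Omega$.

The proof rests on three observations. First, the Lagrangian coefficients depend on $\int_0^t\nabla v$, where $v$ is the Lagrangian velocity, and a bound on $\int_0^t|\nabla v|$ is not needed. After integration in time the fluid equations become a stationary Stokes system, so the displacement is two derivatives smoother than the velocity. Second, the traction exerted by elastic waves oscillates in time, and it too gains a derivative when integrated. We measure this in the space $L^1+B^{-1/2}_{2,1}$ of the time variable, which is stable under multiplication by its own primitives. Third, for short times the reaction of the solid to the motion of the interface is a lower-order term. We prove this by commuting the Lam\'e system with tangential derivatives only.

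Several ingredients come from earlier work. The Lagrangian formulation is that of \cite{CS1}. The splitting into a Stokes problem with prescribed traction and an elastic problem with prescribed displacement is used in \cite{RV,BGT,KLT}, and anisotropic trace estimates for the elastic phase appear in \cite{RV}. Free surface flows without a solid have been solved in critical Besov spaces by $L^1$ maximal regularity \cite{DHMT,OS,SW}. Our space in time replaces $L^1$, and is an elementary relative of the $U^2$ spaces of Koch and Tataru (see \cite{HHK}). The failure in $H^{1/2}$ is of the type called mild ill-posedness in \cite{EM}.

Sections \ref{s2}--\ref{s4} contain the formulation and the statements, and Section \ref{s5} the calculus in time. The two linear problems are treated in Sections \ref{s6} and \ref{s7}. Sections \ref{s8}--\ref{s10} prove well-posedness, and Section \ref{s11} proves sharpness.

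\section{Lagrangian formulation of the problem}\label{s2}

Write $Jy(t)=\int_0^ty$. Let $\eta$ be the flow of $u$, and set $v=u\circ\eta$ and $q=p\circ\eta$. Then
\[
\eta=\mathrm{Id}+\zeta,\qquad \zeta=Jv .
\]
We use the conventions $(\nabla v)_{ij}=\partial_jv^i$ and $A:B=A_{ij}B_{ij}$, and take divergences row by row. With
\[
A=\operatorname{cof}\nabla\eta,\qquad \TT_A(v,q)=\nu(\nabla v\,A^T+A\,\nabla v^T)-q\,\mathrm I,
\]
the problem reads
\begin{subequations}\label{nsl}
\begin{alignat}{2}
v_t-\dv(\TT_A(v,q)A)&=f\circ\eta,\quad A:\nabla v=0&\quad&\text{in }(0,T)\times\Of,\label{nsl.a}\\
w_{tt}-Lw&=f&&\text{in }(0,T)\times\Os,\\
\TT_A(v,q)AN&=\sigma(w)N,\quad w=Jv&&\text{on }(0,T)\times\Gamma,\\
v&=0&&\text{on }(0,T)\times\partial\Omega,\\
(v,w,w_t)|_{t=0}&=(u_0^f,0,u_0^s).
\end{alignat}
\end{subequations}
Here $u_0^f$ and $u_0^s$ are the restrictions of $u_0$ to the two phases. Since $\partial_t\det\nabla\eta=A:\nabla v=0$, we have $A=(\nabla\eta)^{-T}$ along solutions. We regard $f$ as extended to $(0,1)\times\R^3$.

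\section{Notation and conventions}\label{s3}

Throughout, $0<T\le1$. Constants $C$, and those implied by $\lesssim$, depend on the geometry and on $\nu,\lambda,\mu$, but not on $T$. We write $\|\cdot\|_m$ for the $H^m$ norm on an open set, $|\cdot|_m$ for the $H^m(\Gamma)$ norm, and $L^p_TX=L^p(0,T;X)$.

We abbreviate $B^s=B^s_{2,1}$. Spaces on open sets are defined by restriction, and the set is $\Of$ unless another is indicated. We use the following standard facts \cite{Tr}.
\begin{itemize}
\item $B^s=(H^{s_0},H^{s_1})_{\alpha,1}$ for $s=(1-\alpha)s_0+\alpha s_1$, $s_0\neq s_1$, $0<\alpha<1$, with the corresponding interpolation inequality.
\item The trace maps $B^{1/2}$ into $L^2(\Gamma)$, and $B^{s+1/2}$ into $B^s(\Gamma)$ for $s>0$.
\item $B^{1/2}\subset L^3$, and $B^{3/2}$ is an algebra contained in $C(\overline{\Of})\cap W^{1,3}$. Hence $B^{3/2}$ acts by multiplication on $L^2$, $L^3$, $H^1$ and $L^2(\Gamma)$.
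\end{itemize}

Let $H^1_\Gamma=\{\varphi\in H^1(\Of):\varphi|_\Gamma=0\}$, and let $H^{-1}_*$ be its dual, with norm $\|\cdot\|_*$. As in \cite{CS1}, $L^2_{div,f}$ is the space of $u\in L^2(\Omega)$ that are divergence free in $\Of$ and tangent to $\partial\Omega$. Equivalently, $u^f$ is orthogonal to $\nabla H^1_\Gamma$.

Let $\Bo$ be the space of restrictions to $\Of$ of those fields in $B^{1/2}(\R^3)$ which vanish outside $\Omega$. If $v\in H^1$ vanishes on $\partial\Omega$, then $\|v\|_{\Bo}\lesssim\|v\|_0^{1/2}\|v\|_1^{1/2}$. The space of initial data, with its natural norm, is
\[
\X=\{u_0\in L^2_{div,f}:\ u_0^f\in\Bo,\ u_0^s\in B^{1/2}(\Os)\}.
\]

Let $(\Delta_j)_{j\ge0}$ be an inhomogeneous Littlewood--Paley decomposition in time. For a Banach space $X$, define three spaces on $\R$:
\begin{align*}
\B^\theta(X)&=B^\theta_{2,1}(\R;X),& \|y\|_{\B^\theta(X)}&=\textstyle\sum_j2^{j\theta}\|\Delta_jy\|_{L^2X},\\
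\D(X)&=L^1(\R;X)+\B^{-1/2}(X),\\
\M(X)&=\{m:\|m\|_{\M(X)}<\infty\},&\|m\|_{\M(X)}&=\|m\|_{L^\infty X}+\sup_{h\ne0}\frac{\|m(\cdot+h)-m\|_{L^2X}}{|h|^{1/2}}.
\end{align*}
For $|\theta|<1/2$, let $\B^\theta_T(X)$ and $\D_T(X)$ be the closures of $C_c^\infty((0,T);X)$ in $\B^\theta(X)$ and $\D(X)$. By Lemma \ref{local} below, their elements may be identified with distributions on $(0,T)$.

The solution space $\E_T$ is the Banach space of pairs $U=(v,q)$ with $v=0$ on $\partial\Omega$ and
\begin{gather*}
v_t\in\B^{-1/4}_T(L^2),\qquad v\in\B^{1/4}_T(H^1),\qquad q|_\Gamma\in\B^0_T(L^2(\Gamma)),\\
(v,q)\in\B^{-1/4}_T(H^2\times H^1)\cap\D_T(B^{5/2}\times B^{3/2}).
\end{gather*}
Its norm is the sum of these five norms, and $v_t$ denotes the derivative in $(0,T)$. The space $\F_T$ consists of the triples $(F,d,g)$ with
\begin{align*}
F&\in\B^{-1/4}_T(L^2)\cap\D_T(B^{1/2}),\\
d&\in\B^{-1/4}_T(H^1)\cap\D_T(B^{3/2}),\qquad d=Jd_t,\quad d_t\in\B^{-1/4}_T(H^{-1}_*),\\
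g&\in\G_T:=\B^0_T(L^2(\Gamma))\cap\B^{-1/4}_T(H^{1/2}(\Gamma))\cap\D_T(B^1(\Gamma)).
\end{align*}
For strong solutions we also use the norms
\begin{align*}
\|U\|_{\E_T'}&=\|(v_t,v,q)\|_{L^2_T(L^2\times H^2\times H^1)}+\|v\|_{L^\infty_TH^1}+\|1_{(0,T)}(\nabla v,q)\|_{H^{1/4}(\R;L^2(\Gamma))},\\
\|g\|_{\G_T'}&=\|g\|_{L^2_TH^{1/2}(\Gamma)}+\|1_{(0,T)}g\|_{H^{1/4}(\R;L^2(\Gamma))},\\
\|(F,d,g)\|_{\F_T'}&=\|(F,d,d_t)\|_{L^2_T(L^2\times H^1\times H^{-1}_*)}+\|g\|_{\G_T'},\qquad d(0)=0 .
\end{align*}

\section{The main theorems}\label{s4}

\begin{definition}\label{sol}
Let $u_0\in L^2_{div,f}$. A solution of \eqref{nsl} on $(0,T)$ is a triple with
\[
(v,q)\in\E_T,\qquad w\in C([0,T];H^1(\Os))\cap C^1([0,T];L^2(\Os)),
\]
which satisfies \eqref{nsl} in the sense of distributions. Products with $A$ are defined by Lemmas \ref{prod} and \ref{local}, and the trace $\sigma(w)N$ by Lemma \ref{hidden}.
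\end{definition}

\begin{theorem}\label{main}
Let $u_0\in\X$ and $f\in L^2(0,1;H^2(\R^3))$. There is $T>0$ such that \eqref{nsl} has exactly one solution on $(0,T)$. It has the following properties.
\begin{enumerate}
\item[(i)] For every $0\le s<1/2$,
\begin{gather*}
v\in C([0,T];\Bo)\cap L^2_TH^{3/2},\qquad \eta\in C([0,T];B^{5/2}(\Of)),\\
(w,w_t)\in C([0,T];H^{1+s}(\Os)\times H^s(\Os)).
\end{gather*}
Each $\eta(t)$ is a volume-preserving $C^1$ embedding of $\overline{\Of}$ into $\overline\Omega$. In particular, no contact occurs.
\item[(ii)] The same $T$ serves for all data in a neighborhood of $(u_0,f)$. On that neighborhood the solution is a Lipschitz function of the data, in $\E_T$ and in the spaces of {\rm(i)}.
\item[(iii)] If moreover $u_0^f\in H^1(\Of)$ vanishes on $\partial\Omega$, then
\[
v\in H^1(0,T;L^2)\cap L^2_TH^2,\qquad q\in L^2_TH^1
\]
on the same interval, so that \eqref{nsl.a} holds almost everywhere.
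\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $s>1/2$ and fix $f$ as above. The theorem applies to every $u_0\in L^2_{div,f}$ with $u_0^f\in H^s(\Of)$, $u_0^s\in H^s(\Os)$ and $u_0=0$ on $\partial\Omega$. The time $T$ is uniform on bounded sets of such data.
\end{corollary}

\begin{theorem}\label{sharp}
Let $f=0$ and $x_0\in\Gamma$.
\begin{enumerate}
\item[(i)] Let $O$ be either $\Of$ or $\Os$. There are $c>0$, times $t_n\to0$ and data $u^n\in\X\cap C_c^\infty(O)$ such that
\[
\|u^n\|_{B^{1/2}_{2,r}(\R^3)}\to0\quad\text{for every }r>1,
\]
in particular in $H^{1/2}$, with the following property. The solutions $\eta^n$ exist on a common interval, and every unit normal to $\eta^n(t_n,\Gamma)$ at $\eta^n(t_n,x_0)$ is at distance at least $c$ from $N(x_0)$.
\item[(ii)] Let $\mathcal H$ be the space of fields in $H^{1/2}(\R^3)$ that vanish outside $\Os$. For all $u_0$ outside a meagre subset of $\mathcal H$, problem \eqref{nsl} has no solution in the sense of Definition \ref{sol} on any interval.
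\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{main} allows the velocity, including its normal component, to jump across $\Gamma$. It makes no assumption on time derivatives of $f$.
\end{remark}

\begin{remark}
In general the pressure is a distribution in time, with $Jq\in C([0,T];B^{3/2})$. The data in (iii) are dense in $\X$: let $u_0^f$ evolve for a short time by Lemma \ref{stokes} with zero right-hand side. By (ii), every solution is therefore a limit of strong solutions.
\end{remark}

\begin{remark}
In \cite{CS1}, $\Def u$ is replaced by $\nabla u$ in the fluid stress to simplify the notation. The proof of Theorem \ref{main} is the same for that law. The solutions constructed in \cite{CS1} belong to $\E_T$, so for smooth boundaries they are unique without the additional hypotheses made there.
\end{remark}

\section{Preliminary results}\label{s5}

Suppose that $\|x\|_Z\lesssim\|x\|_X^{1-\alpha}\|x\|_Y^\alpha$. H\"older's inequality on each dyadic block gives
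\begin{equation}\label{mix}
\B^{\theta_0}(X)\cap\B^{\theta_1}(Y)\subset\B^{(1-\alpha)\theta_0+\alpha\theta_1}(Z).
\end{equation}
In particular, every $U\in\E_T$ satisfies
\begin{equation}\label{mid}
\|v\|_{\B^0(B^{3/2})}+\|\nabla v\|_{\B^0(L^2(\Gamma))}+\|v\|_{L^2_TH^1(\Gamma)}\lesssim\|U\|_{\E_T}.
\end{equation}

\begin{lemma}\label{prod}
Let a bounded bilinear product $Y\times X\to Z$ be given. The following inclusions hold, with the corresponding estimates.
\begin{enumerate}
\item[(a)] $\M(Y)\cdot\M(X)\subset\M(Z)$, and $\B^{1/2}(X)\subset\M(X)\cap C(\R;X)$.
\item[(b)] For $m\in\M(Y)$, the product $my=\sum_km\,\Delta_ky$ maps $\D(X)$ into $\D(Z)$. It maps $B^\theta_{2,r}(\R;X)$ into $B^\theta_{2,r}(\R;Z)$ for $|\theta|<1/2$ and $r=1,2$.
\item[(c)] If $\theta_1,\theta_2<1/2$ and $\theta_1+\theta_2>0$, then $\B^{\theta_1}(Y)\cdot\B^{\theta_2}(X)\subset\B^{\theta_1+\theta_2-1/2}(Z)$.
\end{enumerate}
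\end{lemma}

\begin{proof}
Write $y_k=\Delta_ky$. The first inclusion in (a) is immediate from the definition. The second follows from Bernstein's inequalities, which give $\|y_k\|_\M\lesssim2^{k/2}\|y_k\|_{L^2}$. We also have
\begin{equation}\label{two}
\|\Delta_jy\|_{L^2}\lesssim2^{j/2}\|y\|_{L^1},\qquad\|\Delta_jy\|_{L^2}\lesssim2^{-j/2}\|y\|_\M\quad(j\ge1).
\end{equation}

For (b), let $\|m\|_\M=1$. Let $m_k$ be a mollification of $m$ at scale $2^{-k}$ with spectrum in $\{|\tau|\le2^{k-3}\}$. Then $\|m_k\|_\M\lesssim1$ and $\|m-m_k\|_{L^2}\lesssim2^{-k/2}$. Split
\[
my_k=m_ky_k+r_k,\qquad r_k=(m-m_k)y_k .
\]
The first term has spectrum in $\{1+|\tau|\simeq2^k\}$ and $L^2$ norm $\lesssim\|y_k\|_{L^2}$. The second satisfies
\[
\|r_k\|_{L^1}\lesssim2^{-k/2}\|y_k\|_{L^2},\qquad\|r_k\|_\M\lesssim2^{k/2}\|y_k\|_{L^2}.
\]
If $y\in\B^{-1/2}$, then $\sum m_ky_k$ converges in $\B^{-1/2}$ and $\sum r_k$ converges in $L^1$. If $y\in L^1$, the series converges in $L^1$ to the pointwise product. This proves the claim for $\D$. By \eqref{two}, $\|\Delta_j(my_k)\|_{L^2}\lesssim2^{-|j-k|/2}\|y_k\|_{L^2}$, which proves the claim for $|\theta|<1/2$.

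For (c), we have $\|\Delta_l(x_jy_k)\|_{L^2}\lesssim2^{\min(j,k,l)/2}\|x_j\|_{L^2}\|y_k\|_{L^2}$. The left side vanishes unless the two largest indices differ by a bounded amount. Summation gives the result.
\end{proof}

By \eqref{two}, for $|\theta|<1/2$, $0<b-a\le1$ and $\kappa\ge1$,
\begin{equation}\label{ind}
\|1_{(a,b)}\|_{\B^\theta}\lesssim(b-a)^{1/2-\theta},\qquad\|1_{(0,\infty)}e^{-\kappa t}\|_{\B^\theta}\lesssim\kappa^{\theta-1/2}.
\end{equation}

\begin{lemma}\label{local}
Let $|\theta|<1/2$.
\begin{enumerate}
\item[(a)] Multiplication by $1_{(0,T)}$ projects $\B^\theta$ onto $\B^\theta_T$ and $\D$ onto $\D_T$, with norm bounded independently of $T$. The product $1_{(0,T)}y$ depends only on the restriction of $y$ to $(0,T)$. It is continuous in $T$ and tends to $0$ as $T\to0$.
\item[(b)] $\|1_{(0,T)}y\|_{\B^\theta}\lesssim T^{1/8}\|y\|_{\B^{\theta+1/8}}$ for $\theta=0$ and $\theta=-1/4$.
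\item[(c)] $J$ maps $\D_T(X)$ into $C([0,T];X)$, and $\|1_{(0,T)}Jy\|_{\M(X)}\lesssim\|y\|_{\D(X)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Indicators of intervals are uniformly bounded in $\M$, so they are uniformly bounded multipliers. For $y\in C_c^\infty$, the product $1_{(a,b)}y$ is continuous in $(a,b)$ by \eqref{ind}. By density this holds for all $y$. Hence $1_{(0,T)}y$ is a limit of products of $1_{(\epsilon,T-\epsilon)}$ with mollifications of $y$ at scales smaller than $\epsilon$, and (a) follows.

Part (b) is Lemma \ref{prod}(c) with $1_{(0,T)}\in\B^{3/8}$.

For (c), note that $Jy=1_{(0,1)}*y$ on $[0,1]$. This convolution maps $L^1$ into $\M\cap C$ by Minkowski's inequality. It maps $\B^{-1/2}$ into $\B^{1/2}$ because $\|\Delta_j1_{(0,1)}\|_{L^1}\lesssim2^{-j}$.
\end{proof}

Consequently every $U\in\E_T$ has $v\in C([0,T];L^2)$ and $JU\in C([0,T];B^{5/2}\times B^{3/2})$. Moreover there is $C_0\ge1$ such that
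\begin{equation}\label{restr}
\|U\|_{\E_t}\le C_0\|U\|_{\E_T}\quad(t\le T),\qquad\lim_{t\to0}\|U\|_{\E_t}=0,
\end{equation}
and $\|U\|_{\E_t}$ is continuous in $t$.

\section{The basic linear problem}\label{s6}

For $\operatorname{Re}z>0$, consider
\begin{equation}\label{res}
zv-\dv\TT(v,q)=F,\quad\dv v=d\ \text{ in }\Of,\quad\TT(v,q)N=g\ \text{ on }\Gamma,\quad v|_{\partial\Omega}=0 .
\end{equation}
We use the classical fact \cite{ADN,SS,BF} that, for $m=0,1$, this problem has a unique solution and
\begin{equation}\label{ell}
\|v\|_{m+2}+\|q\|_{m+1}\le C(z)\big(\|F\|_m+\|d\|_{m+1}+|g|_{m+1/2}\big).
\end{equation}
Every component of $\Of$ meets $\Gamma$, so there is no condition on the mean of $d$ and no free constant in $q$. Let $\mathcal R$ be the solution operator for $z=1$. By real interpolation,
\begin{equation}\label{ellB}
\mathcal R:B^{1/2}\times B^{3/2}\times B^1(\Gamma)\to B^{5/2}\times B^{3/2}\quad\text{is bounded.}
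\end{equation}
The next estimate is also classical (compare \cite{GS}). We include a short proof.

\begin{lemma}\label{resolvent}
For $\operatorname{Re}z\ge1$, the solution of \eqref{res} satisfies
\begin{multline}\label{resest}
|z|\|v\|_0+\|v\|_2+\|q\|_1+|z|^{1/4}(|q|_0+|\nabla v|_0)\\
\lesssim\|F\|_0+\|d\|_1+|z|\|d\|_*+|g|_{1/2}+|z|^{1/4}|g|_0 .
\end{multline}
\end{lemma}

\begin{proof}
Let $(v^*,q^*)$ solve \eqref{res} with data $(\bar v,0,0)$. Testing with $\overline{v^*}$ gives $|z|\|v^*\|_0\le\|v\|_0$. Then \eqref{ell} with $z=1$ gives $\|v^*\|_2+\|q^*\|_1\lesssim\|v\|_0$. By interpolation,
\[
\|v^*\|_1\lesssim|z|^{-1/2}\|v\|_0,\qquad|v^*|_0\lesssim|z|^{-3/4}\|v\|_0 .
\]
Green's formula reads
\[
\|v\|_0^2=\int_{\Of}F\cdot v^*+\int_\Gamma g\cdot v^*-\int_{\Of}q^*d .
\]
Extend $N$ smoothly. The boundary condition shows that $q^*-\nu(\Def v^*)N\cdot N\in H^1_\Gamma$. Hence
\[
|z|\|v\|_0\lesssim\|F\|_0+|z|^{1/4}|g|_0+|z|\|d\|_*+|z|^{1/2}\|d\|_0 .
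\]
Since $\|d\|_0^2\lesssim\|d\|_{-1}\|d\|_1\lesssim\|d\|_*\|d\|_1$, this bounds the first term of \eqref{resest}. The next two are bounded by \eqref{ell} with $z=1$. Finally, $|q|_0\lesssim|g|_0+|\nabla v|_0$ and $|\nabla v|_0\lesssim\|v\|_0^{1/4}\|v\|_2^{3/4}$.
\end{proof}

For $U=(v,q)$, set $\mathcal LU=(v_t-\dv\TT(v,q),\ \dv v,\ \TT(v,q)N)$.

\begin{lemma}\label{stokes}
Let $v_0\in\Bo$ be orthogonal to $\nabla H^1_\Gamma$, and let $(F,d,g)\in\F_T$. There is a unique $U\in\E_T$ with $\mathcal LU=(F,d,g)$ and $v(0)=v_0$. The velocity is the restriction of some $\tilde v\in\B^{1/2}(\Bo)$, and
\[
\|U\|_{\E_T}+\|\tilde v\|_{\B^{1/2}(\Bo)}\lesssim\|v_0\|_{\Bo}+\|(F,d,g)\|_{\F_T}.
\]
If $v_0\in H^1$ vanishes on $\partial\Omega$, then also $\|U\|_{\E'_T}\lesssim\|v_0\|_1+\|(F,d,g)\|_{\F'_T}$.
\end{lemma}

\begin{proof}
\step{Step 1. Uniqueness.} Suppose the data vanish. Then $JU\in C([0,T];H^2\times H^1)$, with $Jv\in C^1([0,T];L^2)$, solves the homogeneous system. The energy identity gives $Jv=0$, and then $Jq=0$. The same argument applies in $\E_T+\E'_T$.

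\step{Step 2. The case $v_0=0$.} Replace $d$ by $d+d(2T-\cdot)$. Since $d(0)=0$, the derivative of this function on $\R$ is $d_t-d_t(2T-\cdot)$, so the norms at most double.

Take the Fourier transform of $e^{-t}(F,d,g)$ and solve \eqref{res} with $z=1+i\tau$. Call the inverse transform $e^{-t}(v,q)$. The solution operator is holomorphic and polynomially bounded in $\operatorname{Re}z\ge1$, so $(v,q)$ vanishes for $t<0$ by the Paley--Wiener theorem. Plancherel's theorem and \eqref{resest}, applied to each dyadic block, give
\[
e^{-t}v\in\B^{3/4}(L^2)\cap\B^{-1/4}(H^2),\qquad e^{-t}q\in\B^{-1/4}(H^1)\cap\B^0(L^2(\Gamma)).
\]
By \eqref{mix}, also $e^{-t}v\in\B^{1/4}(H^1)\cap\B^{1/2}(\Bo)$. In particular $v(0)=0$. We take for $\tilde v$ a smooth cutoff of $v$. By Lemma \ref{local}(a), all the norms in $\E_T$ are now controlled except the one in $\D_T$.

Since $\tilde v\in\B^{1/2}(B^{1/2})$, both $v$ and $v_t$ are bounded in $\D_T(B^{1/2})$. On $(0,T)$ we have
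\[
(v,q)=\mathcal R(F+v-v_t,\ d,\ g),
\]
so \eqref{ellB} bounds $(v,q)$ in $\D_T(B^{5/2}\times B^{3/2})$.

The estimate in $\E_T'$ follows by integrating the square of \eqref{resest} in $\tau$ and using Lemma \ref{prod}(b) with $r=2$.

\step{Step 3. General $v_0$.} The fields in $B^{1/2}(\R^3)$ supported in $\overline\Omega$ form the space $(L^2(\Omega),H^3_0(\Omega))_{1/6,1}$ \cite[\S4.3.2]{Tr}. Thus $v_0=\sum_{k\ge0}u_k$ in $\Of$, with
\[
u_k\in H^3_0(\Omega),\qquad\|u_k\|_m\le c_k2^{k(m-1/2)}\quad(0\le m\le3),\qquad\sum c_k\lesssim\|v_0\|_{\Bo}.
\]
Put $v^0=\sum_ke^{-4^k|t|}u_k$, which is bounded in $\B^{1/2}(\Bo)$ by $C\sum c_k$. By \eqref{ind}, the restriction of the $k$th term to $(0,T)$ has norm $\lesssim c_k$ in $\B^{1/4}_T(H^1)$, in $\B^{-1/4}_T(H^2)$ and in $L^1_TB^{5/2}$. Its time derivative has norm $\lesssim c_k$ in $\B^{-1/4}_T(L^2)$ and in $L^1_TB^{1/2}$. Hence $(v^0,0)\in\E_T$.

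For $\varphi\in H^1_\Gamma$ we have $(\dv v^0,\varphi)=-(v^0,\nabla\varphi)$, and this vanishes at $t=0$. Together with \eqref{mid}, this shows that $\mathcal L(v^0,0)\in\F_T$. Subtracting $(v^0,0)$ reduces the problem to Step 2.

If $v_0\in H^1$, extend it to $H^1_0(\Omega)$ and let $v^0$ be its evolution under the Dirichlet heat semigroup. Then $(v^0,0)\in\E_T'$ and $\mathcal L(v^0,0)\in\F_T'$, and we conclude in the same way.
\end{proof}

We write $\mathcal S(F,d,g)$ for the solution with $v_0=0$.

\section{Estimates for the elastic traction}\label{s7}

On a smooth bounded open set $O$, consider
\begin{equation}\label{lame}
w_{tt}-Lw=F,\qquad w|_{\partial O}=h,\qquad(w,w_t)(0)=(w_0,w_1).
\end{equation}
The following is the hidden regularity theorem of \cite{LLT}. For the Lam\'e system see \cite{RV,BGT,FM}.

\begin{lemma}\label{hidden}
Let $t_0\le2$ and $\Sigma=(0,t_0)\times\partial O$. Let $w_0\in H^1_0(O)$, $w_1\in L^2(O)$, $F\in L^1_{t_0}L^2$ and $h\in H^1(\Sigma)$, with $h(0)=0$. Then \eqref{lame} has a unique solution with $(w,w_t)\in C([0,t_0];H^1\times L^2)$, and
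\[
\sup_t(\|w\|_1+\|w_t\|_0)+\|\nabla w\|_{L^2(\Sigma)}\lesssim\|w_0\|_1+\|w_1\|_0+\|F\|_{L^1_{t_0}L^2}+\|h\|_{H^1(\Sigma)}
\]
uniformly in $t_0$. The solution is smooth if the data are smooth and vanish near $\{0\}\times\partial O$.
\end{lemma}

We recall why the constant is uniform. Let $\mathcal E$ be the square of the supremum and $\mathcal I$ the square of the right side. The multiplier $w_t$ gives $\mathcal E\lesssim\mathcal I+\|h_t\|_{L^2(\Sigma)}\|\nabla w\|_{L^2(\Sigma)}$. The multiplier $\partial_nw$, with $n$ a smooth extension of the normal, gives $\int_\Sigma\mu|\partial_nw|^2+(\lambda+\mu)|n\cdot\partial_nw|^2\lesssim\mathcal E+\mathcal I$.

\subsection{Tangential regularity in a collar}

Let $\rho=\operatorname{dist}(\cdot,\Gamma)$. Fix $\delta>0$ so small that $\mathcal C=\{x\in\Os:\rho<\delta\}$ is a smooth collar, with $\rho$ smooth on its closure. Extend $N$ by $N=\nabla\rho$. The \emph{collar problem} is \eqref{lame} on $\mathcal C$, with $h=0$ on $\{\rho=\delta\}$.

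\begin{lemma}\label{collar}
Let $F=0$, $w_0\in H^1_0(\mathcal C)$ and $h(0)=0$. For $m=0,1,2$ and $t_0\le2$, the solution of the collar problem satisfies
\[
\|\sigma(w)N\|_{L^2_{t_0}H^m(\Gamma)}\lesssim\|w_0\|_{m+1}+\|w_1\|_m+\|h\|_{L^2_{t_0}H^{m+1}(\Gamma)}+\|h_t\|_{L^2_{t_0}H^m(\Gamma)}.
\]
No further compatibility condition is needed.
\end{lemma}

\begin{proof}
The fields $Y_i=\partial_i-N_i\partial_N$ span the tangent planes of the level sets of $\rho$. The commutators $[Y_i,Y_j]$ and $[Y_i,\partial_N]$ annihilate $\rho$, so they are combinations of the $Y_k$. Let $P=N\otimes N$ and define
\[
Z_i=Y_i+P\,(Y_iP)-(Y_iP)\,P .
\]
Differentiating $P^2=P$ shows that $[Z_i,P]=0$.

Let $\mathcal Q$ be the class of operators $\sum_jQ_jZ_j+Q_0$, where the $Q_j$ have order at most one and smooth matrix coefficients. We have
\[
L\in\big(\mu\,\mathrm I+(\lambda+\mu)P\big)\partial_N^2+\mathcal Q .
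\]
The operator $Z_i$ has scalar principal part and commutes with the coefficient of $\partial_N^2$. Hence $[Z_i,L]\in\mathcal Q$. By induction, for any product $Z^\alpha$ of at most $m$ of the $Z_i$,
\[
\|[Z^\alpha,L]w\|_0\lesssim\sum_{|\beta|\le m}\|Z^\beta w\|_1 .
\]

For a smooth solution, $Z^\alpha w$ solves the collar problem with force $[Z^\alpha,L]w$ and boundary value $Z^\alpha h$. Lemma \ref{hidden} and Gronwall's inequality give
\[
\sum_{|\alpha|\le m}\Big(\sup_t\|Z^\alpha w\|_1+\|\nabla Z^\alpha w\|_{L^2(\Sigma)}\Big)\lesssim\sum_{|\alpha|\le m}\Big(\|Z^\alpha w_0\|_1+\|Z^\alpha w_1\|_0+\|Z^\alpha h\|_{H^1(\Sigma)}\Big).
\]
The left side controls the traction in $L^2_{t_0}H^m(\Gamma)$.

Identify $\mathcal C$ with $(0,\delta)\times\Gamma$. The norms of $w_0$ and $w_1$ on the right are those of $H^1_0(0,\delta;H^m(\Gamma))\cap L^2(0,\delta;H^{m+1}(\Gamma))$ and $L^2(0,\delta;H^m(\Gamma))$. The space $C_c^\infty(\mathcal C)$ is dense in both. Likewise $h$ is a limit of smooth functions vanishing near $t=0$. The lemma follows by density.
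\end{proof}

Let $g^\flat$ be the traction on $\Gamma$ for the collar problem with $(w_0,w_1,F,h)=(0,u_0^s,f,0)$. For $U\in\E_T$, extend $v$ by zero outside $(0,T)$, and let $Kv$ be the traction for the data $(0,0,0,Jv|_\Gamma)$.

\begin{lemma}\label{speed}
There is $T_0\in(0,1]$, depending only on the geometry and on $\lambda,\mu$, with the following property. If $T\le T_0$ and $w$ solves \eqref{lame} on $\Os$ with data $(0,u_0^s,f,Jv|_\Gamma)$, then
\[
\sigma(w)N=g^\flat+Kv\quad\text{on }(0,T)\times\Gamma .
\]
\end{lemma}

\begin{proof}
Let $y$ be $J^2$ applied to the difference between $w$ and the solution of the collar problem with the same data. Then $y$ solves the homogeneous system in $\mathcal C$, has zero initial data and vanishes on $\Gamma$. By elliptic regularity it is in $H^2$ on $\{\rho<\delta/2\}$. For a large constant $c$, the integral of $|y_t|^2+\sigma(y):\nabla y$ over $\{\rho<\delta/2-ct\}$ is nonincreasing. Hence $y=0$ near $\Gamma$ for $t\le T_0=\min(1,\delta/4c)$, and the two tractions agree.
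\end{proof}

\subsection{The traction produced by the data}

Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$.

\begin{lemma}\label{flat}
$\|g^\flat\|_{\G_T}+\|g^\flat\|_{\G'_T}\lesssim\|u_0^s\|_{B^{1/2}(\Os)}+\|f\|_{L^1_1B^{1/2}(\Os)}$.
\end{lemma}

\begin{proof}
Let $g[u]$ be the traction for the data $(0,u,0,0)$. By time reversal, Lemma \ref{collar} applies to it on $(-2,2)$. By Duhamel's formula, $g^\flat$ is $g[u_0^s]$ plus an integral of translates of the functions $1_{(0,1)}g[f(t')]$. In view of Lemma \ref{local}(a), it is enough to bound $\chi g[u]$ by $\|u\|_{B^{1/2}(\mathcal C)}$ in the three spaces
\[
H^{1/4}(\R;L^2(\Gamma))\subset\B^0(L^2(\Gamma)),\qquad L^2H^{1/2}(\Gamma)\subset\B^{-1/4}(H^{1/2}(\Gamma)),\qquad\B^{-1/2}(B^1(\Gamma)).
\]

The map $u\mapsto\chi g[u]$ sends $L^2(\mathcal C)$ into $L^2L^2(\Gamma)$. It sends $H^1_0(\mathcal C)$ into $H^1(\R;L^2(\Gamma))$, because $w_t$ has data $(u,0,0,0)$. Since $[L^2,H^1_0]_{1/4}=H^{1/4}\supset B^{1/2}$, the first bound follows.

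Next, restrict to $\mathcal C$ the Littlewood--Paley pieces of an extension of $u$. This gives $u=\sum u_k$ with
\[
\|u_k\|_m\le c_k2^{k(m-1/2)}\quad(-1\le m\le2),\qquad\sum c_k\lesssim\|u\|_{B^{1/2}}.
\]
By Lemma \ref{collar} and interpolation, with time norms over $(-2,2)$,
\[
\|g[u_k]\|_{L^2H^{1/2}(\Gamma)}\lesssim c_k,\qquad\|g[u_k]\|_{L^2B^1(\Gamma)}\lesssim2^{k/2}c_k .
\]
The first inequality gives the second bound.

For the third, let $\phi_k\in H^1_0(\mathcal C)$ solve $L\phi_k=u_k$. Let $G_k$ be the traction for the data $(\phi_k,0,0,0)$. Then $\partial_tG_k=g[u_k]$. For $m=0,2$ we have $\|\phi_k\|_{m+1}\lesssim\|u_k\|_{m-1}\le c_k2^{k(m-3/2)}$. Lemma \ref{collar} therefore gives $\|G_k\|_{L^2B^1(\Gamma)}\lesssim2^{-k/2}c_k$. It follows that
\[
\|\chi G_k\|_{\B^{1/2}(B^1(\Gamma))}\lesssim\|\chi G_k\|_{L^2B^1(\Gamma)}^{1/2}\|\chi G_k\|_{H^1(\R;B^1(\Gamma))}^{1/2}\lesssim c_k .
\]
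Thus $\chi g[u_k]=\partial_t(\chi G_k)-\chi'G_k$ has norm $\lesssim c_k$ in $\B^{-1/2}(B^1(\Gamma))$. Summing over $k$ finishes the proof.
\end{proof}

\subsection{The reaction of the solid}

\begin{lemma}\label{K}
For $U\in\E_T$, we have $\|Kv\|_{\G_T}\lesssim T^{1/8}\|U\|_{\E_T}$ and $\|Kv\|_{\G'_T}\lesssim\|U\|_{\E_T}$.
\end{lemma}

\begin{proof}
Normalize $\|U\|_{\E_T}=1$. We show that
\begin{equation}\label{Kb}
\|\chi Kv\|_{\B^{1/4}(L^2(\Gamma))}+\|Kv\|_{L^2_1B^1(\Gamma)}\lesssim1 .
\end{equation}
The lemma then follows from Lemma \ref{local}(b), the inclusion $L^2\subset\B^{-1/8}$, and the bound $\|\cdot\|_{L^1_T}\le T^{1/2}\|\cdot\|_{L^2_T}$.

\step{Step 1. Regularity in time.} The operator $K$ commutes with translations to the right. For $0<\epsilon<1$, the primitive of $v-v(\cdot-\epsilon)$ is $\int_{t-\epsilon}^tv$. Lemma \ref{collar} with $m=0$ therefore gives
\[
\|Kv-Kv(\cdot-\epsilon)\|_{L^2(-\infty,2;L^2(\Gamma))}\lesssim\|v-v(\cdot-\epsilon)\|_{L^2L^2(\Gamma)}+\epsilon\|v\|_{L^2H^1(\Gamma)}.
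\]
Integrate against $\epsilon^{-5/4}d\epsilon$. By \eqref{mid} and the description of $\B^{1/4}$ by differences, the first term of \eqref{Kb} is bounded.

\step{Step 2. Regularity in space.} Let $\Pi_k$ be the spectral projection of $(1-\Delta_\Gamma)^{1/2}$ on $[2^k,2^{k+1})$, so that $\|y\|_{B^s(\Gamma)}\simeq\sum_k2^{ks}|\Pi_ky|_0$. Put $h=Jv|_\Gamma$. Apply Lemma \ref{collar} with $m=0,2$ to each $\Pi_kh$ and interpolate. This gives
\begin{equation}\label{Ksum}
\|Kv\|_{L^2_1B^1(\Gamma)}\lesssim\sum_k2^k\|\Pi_kv\|_{L^2L^2(\Gamma)}+\sum_k2^{2k}\|\Pi_kh\|_{L^2_1L^2(\Gamma)}.
\end{equation}
The first sum is at most a constant times
\[
\sum_j\|\Delta_jv\|_{L^2H^{1/2}(\Gamma)}^{1/2}\|\Delta_jv\|_{L^2H^{3/2}(\Gamma)}^{1/2}\lesssim\|v\|_{\B^{1/4}(H^1)}+\|v\|_{\B^{-1/4}(H^2)}\le1 .
\]

For the second sum, write $v|_\Gamma=v'+v''$ with $v'$ bounded in $L^1B^2(\Gamma)$ and $v''$ bounded in $\B^{-1/2}(B^2(\Gamma))$. On $(0,1)$ we have $h=h'+h''$, where $h'=1_{(0,1)}*v'$ and $h''=1_{(0,1)}*v''$. By Young's inequality, $h'$ contributes at most $C\|v'\|_{L^1B^2(\Gamma)}$. The function $h''$ is bounded in $\B^{1/2}(B^2(\Gamma))$.

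On $(0,1)$ one has $\|y\|_{L^2}^2\le\|y\|_{L^1}(\|y\|_{L^1}+\|y_t\|_{L^1})$, and hence
\[
\|y\|_{L^2}\lesssim2^{j/2}\|y\|_{L^1}+2^{-j/2}\|y_t\|_{L^1}.
\]
Apply this to $y=\Pi_k\Delta_jh''$. The sum over $k$ can now be taken inside the time integral, and Bernstein's inequality gives
\[
\sum_k2^{2k}\|\Pi_k\Delta_jh''\|_{L^2_1L^2(\Gamma)}\lesssim2^{j/2}\|\Delta_jh''\|_{L^2B^2(\Gamma)}.
\]
Summing over $j$ bounds the second sum in \eqref{Ksum}.
\end{proof}

\section{The fixed-point scheme for the nonlinear problem}\label{s8}

For $U\in\E_T$, let $\zeta$, $\eta$ and $A$ be as in Section \ref{s2}, and set
\[
G=\TT_A(v,q)A-\TT(v,q),\qquad\mathcal N(U)=\big(\dv G,\ (\mathrm I-A):\nabla v,\ -GN\big).
\]

\begin{lemma}\label{nonlin}
There is $r_0\in(0,1]$ such that, whenever $\|U\|_{\E_T},\|\tilde U\|_{\E_T}\le r\le r_0$,
\begin{align}
\|\mathcal N(U)-\mathcal N(\tilde U)\|_{\F_T}&\lesssim r\|U-\tilde U\|_{\E_T},&\|\mathcal N(U)\|_{\F'_T}&\lesssim r\|U\|_{\E'_T},\label{N1}\\
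\|f\circ\eta-f\circ\tilde\eta\|_{L^2_TH^1}&\lesssim\|f\|_{L^2_TH^2}\|U-\tilde U\|_{\E_T},&\|f\circ\eta\|_{L^2_TH^1}&\lesssim\|f\|_{L^2_TH^2}.\label{N2}
\end{align}
\end{lemma}

\begin{proof}
Let $E=1_{(0,T)}\nabla\zeta$. By Lemma \ref{local}(c),
\[
\|E\|_{\M(B^{3/2})}\lesssim\|U\|_{\E_T},
\]
and $\M(B^{3/2})$ is an algebra. Each entry of $G$ and of $d=(\mathrm I-A):\nabla v$ is a sum of terms $p(E)y$. Here $p$ is a polynomial with $p(0)=0$, and $y$ is an entry of $(\nabla v,q)$. By \eqref{mid}, $y$ is bounded by $C\|U\|_{\E_T}$ in
\[
\B^{-1/4}_T(H^1)\cap\D_T(B^{3/2})\cap\B^0_T(L^2(\Gamma)).
\]
By Lemma \ref{prod}(b), $p(E)$ is a multiplier of norm $\lesssim r$ on each of these spaces. This controls every part of the $\F_T$ norm except that of $d_t$.

By Piola's identity, $d=\dv R$ with $R=(\mathrm I-A)^Tv$. The field $R$ vanishes on $\partial\Omega$ and at $t=0$. So it suffices to bound
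\[
R_t=(\mathrm I-A)^Tv_t-A_t^Tv\quad\text{in }\B^{-1/4}_T(L^2).
\]
(The product rule is justified by mollifying $v$ in time.) The first term is covered by Lemma \ref{prod}(b). In the second, $A_t$ is a polynomial in $E$ times $\nabla v$, so it is bounded in $\B^0(L^3)$ by \eqref{mid}. Also $v$ is bounded in $\B^{1/4}(L^6)$. Lemma \ref{prod}(c) puts the product in $\B^{-1/4}(L^2)$.

Every term is multilinear in $U$, of degree at least two. The first estimate in \eqref{N1} follows. For the second, use Lemma \ref{prod}(b) on $H^{1/4}(\R;L^2(\Gamma))$, the bound $\|E\|_{L^\infty B^{3/2}}\lesssim r$, and
\[
\|A_t^Tv\|_{L^2_TL^2}\lesssim\|\nabla v\|_{L^2_TL^3}\|v\|_{L^\infty_TL^6}\lesssim r\|U\|_{\E'_T}.
\]

Finally, extend $\zeta$ to $\R^3$ by a fixed linear extension operator for $B^{5/2}$. Choose $r_0$ so that the extension satisfies $\|\nabla\zeta\|_{L^\infty}\le1/2$. The maps $\eta_\theta=\theta\eta+(1-\theta)\tilde\eta$, $0\le\theta\le1$, are then uniformly bi-Lipschitz $C^1$ diffeomorphisms of $\R^3$. The identity
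\[
f\circ\eta-f\circ\tilde\eta=\int_0^1(\nabla f\circ\eta_\theta)(\zeta-\tilde\zeta)\,d\theta
\]
and a change of variables give \eqref{N2}.
\end{proof}

Let $U^0\in\E_1$ solve $\mathcal LU^0=(0,0,g^\flat)$ with initial velocity $u_0^f$. By Lemmas \ref{stokes} and \ref{flat},
\begin{equation}\label{U0}
\|U^0\|_{\E_1}\lesssim\|u_0\|_\X+\|f\|_{L^2_1H^2}.
\end{equation}
For $T\le T_0$, define
\[
\Theta(U)=U^0+\mathcal S\big(\mathcal N(U)+(f\circ\eta,\,0,\,Kv)\big).
\]
Let $\|U\|_{\E_T}\le r_0$. By Lemmas \ref{stokes}, \ref{hidden} and \ref{speed}, $U$ is the fluid part of a solution of \eqref{nsl} if and only if $U=\Theta(U)$. In that case $w$ is determined by Lemma \ref{hidden}.

We have $\|(F,0,0)\|_{\F_T}\lesssim\|F\|_{L^2_TH^1}$. So Lemmas \ref{K} and \ref{nonlin} give a constant $C_1$ such that, on the ball of radius $r\le r_0$,
\begin{align}
\|\Theta(U)-\Theta(\tilde U)\|_{\E_T}&\le C_1\big(r+T^{1/8}+\|f\|_{L^2_TH^2}\big)\|U-\tilde U\|_{\E_T},\label{contr}\\
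\|\Theta(0)\|_{\E_T}&\le\|U^0\|_{\E_T}+C_1\|f\|_{L^2_TH^2},\\
\|\Theta(U)\|_{\E'_T}&\le\|U^0\|_{\E'_T}+C_1\big(r+\|f\|_{L^2_TH^2}\big)+C_1r\|U\|_{\E'_T}.\label{strong}
\end{align}

\section{Proof of Theorem \ref{main}}\label{s9}

Fix $r\le r_0$ with $C_1r\le1/4$. By \eqref{restr} we can choose $T\le T_0$ such that
\begin{equation}\label{choice}
C_1\big(T^{1/8}+\|f\|_{L^2_TH^2}\big)<\frac14,\qquad\|U^0\|_{\E_T}+C_1\|f\|_{L^2_TH^2}<\frac r{4C_0}.
\end{equation}
Then $\Theta$ is a contraction, with constant $1/2$, of the closed ball of radius $r$ in $\E_T$. Its fixed point gives a solution, and
\begin{equation}\label{small}
\|U\|_{\E_T}\le2\|\Theta(0)\|_{\E_T}\le r/(2C_0).
\end{equation}
Uniqueness is proved in Section \ref{s10}.

\step{Proof of (i).} The regularity of $v$ and $\eta$ follows from Lemma \ref{stokes}, \eqref{mid} and Lemma \ref{local}(c). With $\zeta$ extended as above, the maps $\mathrm{Id}+\theta\zeta(t)$, $0\le\theta\le1$, are $C^1$ diffeomorphisms of $\R^3$ that fix $\partial\Omega$ pointwise. They therefore preserve $\Omega$. We noted in Section \ref{s2} that $\det\nabla\eta=1$ in $\Of$.

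For the solid, write $w=w^\flat+w^\sharp$, where the two parts solve \eqref{lame} on $\Os$ with data $(0,u_0^s,f,0)$ and $(0,0,0,h)$, $h=Jv|_\Gamma$. For $s<1/2$ we have $[L^2,H^1_0]_s=H^s$, so the spectral theorem gives the stated regularity of $w^\flat$.

If $h\in H^2(\Sigma)$ and $h(0)=h_t(0)=0$, then Lemma \ref{hidden} for $w^\sharp_t$ and elliptic regularity give $(w^\sharp,w^\sharp_t)\in C([0,T];H^2\times H^1)$. By interpolation \cite{LM}, $(w^\sharp,w^\sharp_t)\in C([0,T];H^{1+s}\times H^s)$ whenever $h\in H^{1+s}(\Sigma)$, $h(0)=0$ and $s<1/2$. Our $h$ is of this kind. Indeed $h\in C([0,T];B^2(\Gamma))$, and $h_t$ is the restriction of an element of $\B^{1/2}(L^2(\Gamma))$.

\step{Proof of (ii).} By \eqref{U0} and linearity, \eqref{choice} is an open condition on $(u_0,f)$. By \eqref{U0}, \eqref{N2} and \eqref{contr}, two solutions satisfy
\[
\|U-\tilde U\|_{\E_T}\le C\big(\|u_0-\tilde u_0\|_\X+\|f-\tilde f\|_{L^2_1H^2}\big)+\tfrac12\|U-\tilde U\|_{\E_T}.
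\]
The remaining norms are controlled by the linear estimates used for (i).

\step{Proof of (iii).} Now $U^0\in\E'_T$, by Lemmas \ref{stokes} and \ref{flat}. By \eqref{strong}, the iterates $\Theta^n(0)$ are bounded in $\E'_T$. They converge to $U$ in $\E_T$, so $U\in\E'_T$ by weak compactness.

\smallskip
Corollary \ref{cor} follows from (ii), since bounded sets of the data considered there are relatively compact in $\X$.

\section{Uniqueness}\label{s10}

Let $U$ be the solution just constructed. Let $\tilde U$ be the fluid part of any solution on $(0,T')$, $T'\le T$, with the same data. We do not assume that $\tilde U$ is small.

Let $t_*$ be the supremum of the $t\in[0,T']$ such that $U=\tilde U$ on $(0,t)$, and suppose that $t_*<T'$. By Lemma \ref{local}(a), $\|U-\tilde U\|_{\E_t}\to0$ as $t\downarrow t_*$. By \eqref{restr} and \eqref{small}, $\|U\|_{\E_t}\le r/2$. Hence, for some $t>t_*$, both $U$ and $\tilde U$ are fixed points of $\Theta$ in the ball of radius $r$ in $\E_t$. Estimate \eqref{contr} holds on $(0,t)$ with constant $1/2$, so $U=\tilde U$ there. This is a contradiction.

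The elastic displacements then agree by Lemma \ref{hidden}. This completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{sharp}}\label{s11}

Choose coordinates $x=(x',x_3)$ with $x_0=0$ and $N(0)=-e_3$. Consider the stationary operator
\[
\mathcal T(\zeta,Q,\Phi)=\big(\zeta-\dv\TT(\zeta,Q),\ -L\Phi,\ \dv\zeta,\ \Phi|_\Gamma,\ \TT(\zeta,Q)N-\sigma(\Phi)N\big).
\]
It acts on $(\zeta,Q,\Phi)\in B^{5/2}(\Of)\times B^{3/2}(\Of)\times B^{5/2}(\Os)$ with $\zeta=0$ on $\partial\Omega$. One can solve first the Dirichlet problem for $\Phi$ and then use \eqref{ellB}. So $\mathcal T$ is an isomorphism onto
\[
\mathbb Y=B^{1/2}(\Of)\times B^{1/2}(\Os)\times B^{3/2}(\Of)\times B^2(\Gamma)\times B^1(\Gamma).
\]
Define $\ell(u)=\partial_1\zeta^3(0)$, where $\mathcal T(\zeta,Q,\Phi)=(u^f,u^s,0,0,0)$. This functional is bounded on $B^{1/2}(\Of)\times B^{1/2}(\Os)$.

\begin{lemma}\label{profile}
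Let $O$ be $\Of$ or $\Os$. There is $\phi\in C_c^\infty(\R^3;\R^3)$ such that, for all large $\kappa$, the field $\phi_\kappa=\kappa\phi(\kappa\,\cdot)$ lies in $\X\cap C_c^\infty(O)$ and satisfies $\ell(\phi_\kappa)\ge1/2$.
\end{lemma}

\begin{proof}
\step{Step 1. A flat interface.} We first solve
\begin{equation}\label{half}
\begin{aligned}
&-\dv\TT(\zeta,Q)=\phi^f,\quad\dv\zeta=0\quad(x_3>0),\qquad-L\Phi=\phi^s\quad(x_3<0),\\
&\Phi=0,\quad\TT(\zeta,Q)e_3=\sigma(\Phi)e_3\quad(x_3=0),
\end{aligned}
\end{equation}
with $\partial_1\zeta^3(0)=1$. Let $\Lambda=(-\Delta_{x'})^{1/2}$. For scalar $\psi$, the field $V\psi=(\partial_1\partial_3\psi,\partial_2\partial_3\psi,\Lambda^2\psi)$ is divergence free. Choose a real $\varphi$ on $\R^2$ with $\hat\varphi\in C_c^\infty(\R^2\setminus\{0\})$ and $\partial_1\Lambda^2\varphi(0)=1$.

If $O=\Of$, put $b(s)=se^{-s}+\chi(s)\cosh s$ and
\[
\psi=b(x_3\Lambda)\varphi,\quad\pi=-2\Lambda^2e^{-x_3\Lambda}\varphi,\qquad(\zeta,Q,\Phi)=(V\psi,\ \nu\partial_3\pi,\ 0).
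\]
Since $b(0)=b'(0)=1$ and $b''(0)=-1$, we have $\TT(\zeta,Q)e_3=0$ on $\{x_3=0\}$. Since $\pi$ is harmonic, $\nabla Q=\nu V\pi$. Thus \eqref{half} holds with $\phi^s=0$ and $\phi^f=\nu V(\pi-\Delta\psi)$. We have $b''-b=-2e^{-s}$ for small $s$ and for large $s$. So, in the upper half-space, $\pi-\Delta\psi$ is supported in a slab $0<c\le x_3\le C$.

If $O=\Os$, put $\zeta=V(e^{-x_3\Lambda}\varphi)$ and $Q=0$, so that $\phi^f=0$. Let $\Phi_0$ solve $L\Phi_0=0$ with Cauchy data $\Phi_0=0$ and $\sigma(\Phi_0)e_3=\TT(\zeta,0)e_3$ on $\{x_3=0\}$. After a Fourier transform in $x'$, this is a linear ordinary differential system in $x_3$, for frequencies in a compact set. Take $\Phi=\chi(x_3)\Phi_0$. Then $\phi^s=-L\Phi$ is supported in $\{-2\le x_3\le-1\}$.

In both cases $\zeta^3=\Lambda^2\varphi$ on $\{x_3=0\}$, so $\partial_1\zeta^3(0)=1$. The functions are smooth on $\R^3$, and they decay rapidly, with all derivatives, in the half-spaces where they are used.

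\step{Step 2. Truncation.} Let $\chi_R=\chi(|x|/R)$, and multiply $\zeta$, $Q$ and $\Phi$ by $\chi_R$. In the first case let $\phi=\nu V(\chi_R(\pi-\Delta\psi))$ in $\{x_3>0\}$. In the second let $\phi=\chi_R\phi^s$ in $\{x_3<0\}$. Extend $\phi$ by zero. It has compact support in the open half-space, so $\phi_\kappa\in\X\cap C_c^\infty(O)$ for large $\kappa$.

The five equations in \eqref{half} now hold up to smooth compactly supported errors. The sum $e_R$ of their $H^3$ norms, on the half-spaces and on the plane, tends to $0$ as $R\to\infty$.

\step{Step 3. Rescaling.} Put
\[
W_\kappa=\big(\kappa^{-1}\zeta(\kappa\,\cdot),\ Q(\kappa\,\cdot),\ \kappa^{-1}\Phi(\kappa\,\cdot)\big).
\]
As $\kappa\to\infty$, the surface $\kappa\Gamma$ converges smoothly to $\{x_3=0\}$ on compact sets. Estimate each component of the error by $\|\cdot\|_{B^s}\lesssim\|\cdot\|_{L^2}^{1-s/3}\|\cdot\|_{H^3}^{s/3}$. In each case the powers of $\kappa$ cancel, and the zero-order term $\kappa^{-1}\zeta(\kappa\,\cdot)$ tends to $0$ in $B^{1/2}$. We obtain
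\[
\limsup_{\kappa\to\infty}\|\mathcal TW_\kappa-(\phi_\kappa^f,\phi_\kappa^s,0,0,0)\|_{\mathbb Y}\le Ce_R,
\]
with $C$ independent of $R$. Hence $\limsup_\kappa|\ell(\phi_\kappa)-1|\le Ce_R$, and it remains to fix $R$ large.
\end{proof}

From now on, constants may depend on $\phi$.

\step{Proof of (i).} For small $\epsilon>0$ and large $n$, let
\[
u^n=\frac\epsilon n\sum_{k=n+1}^{2n}\phi_{2^k}.
\]
The $j$th spatial Littlewood--Paley block of $\phi_{2^k}$ has $L^2$ norm $\lesssim2^{-j/2}2^{-|j-k|/2}$. Therefore
\begin{equation}\label{un}
\|u^n\|_\X\lesssim\epsilon,\quad\|u^n\|_{B^{1/2}_{2,r}}\lesssim\epsilon\,n^{1/r-1},\quad\|u^n\|_0\lesssim2^{-n/2},\quad\ell(u^n)\ge\epsilon/2 .
\end{equation}
If $\epsilon$ is small, \eqref{choice} holds with $T$ independent of $n$, and $\|U\|_{\E_T}\lesssim\epsilon$. On $(0,1/n)$ we have $U-U^0=\mathcal S(\mathcal N(U)+(0,0,Kv))$. Write $U^0=(v^0,q^0)$ and $(\zeta^0,Q^0)=JU^0$. Lemmas \ref{K} and \ref{nonlin} give
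\begin{equation}\label{err}
\sup_{t\le1/n}\|\nabla\zeta(t)-\nabla\zeta^0(t)\|_{L^\infty}\lesssim\epsilon^2+n^{-1/8}\epsilon .
\end{equation}

Let $w^\flat$ solve \eqref{lame} on $\Os$ with data $(0,(u^n)^s,0,0)$, and put $W=Jw^\flat$. By Lemma \ref{speed}, the traction of $w^\flat$ is $g^\flat$ for $t\le T_0$. Integrating the linear equations in time gives
\begin{equation}\label{int}
\begin{gathered}
-\dv\TT(\zeta^0,Q^0)=(u^n)^f-v^0,\qquad-LW=(u^n)^s-w^\flat_t,\\
\TT(\zeta^0,Q^0)N=Jg^\flat=\sigma(W)N,
\end{gathered}
\end{equation}
together with $\dv\zeta^0=0$ and $W|_\Gamma=0$. Let a bar denote the average over $(0,1/n)$. Then
\[
\mathcal T(\bar\zeta^0,\bar Q^0,\bar W)=\big((u^n)^f+\bar\zeta^0-\bar v^0,\ (u^n)^s-n\,w^\flat(1/n),\ 0,\ 0,\ 0\big).
\]
Lemma \ref{hidden} and the energy estimate for the Stokes system give
\[
\sup_t\|w^\flat\|_1+\|g^\flat\|_{L^2_1L^2(\Gamma)}+\|v^0\|_{L^2_1H^1}\lesssim\|u^n\|_0 .
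\]
So $\bar\zeta^0$, $\bar v^0$ and $n\,w^\flat(1/n)$ are $O(n2^{-n/2})$ in $H^1\subset B^{1/2}$. Hence
\[
\partial_1(\bar\zeta^0)^3(0)=\ell(u^n)+o(1).
\]
Fix $\epsilon$ small. By \eqref{un} and \eqref{err}, for large $n$ there is $t_n\le1/n$ with $\partial_1\zeta^3(t_n,0)\ge\epsilon/4$.

The vector $\tau=e_1+\partial_1\zeta(t_n,0)$ is tangent to the deformed interface, and $|\tau|\le2$. Any unit normal $N'$ at that point therefore satisfies
\[
|N'-N(0)|\ge\tfrac12|(N'-N(0))\cdot\tau|=\tfrac12|\tau^3|\ge\epsilon/8 .
\]

\step{Proof of (ii).} For $u\in\mathcal H$, let $\Phi_u\in H^1_0(\Os)$ solve $-L\Phi_u=u$. Set
\[
\mathcal H_0=\{u\in\mathcal H:\ \sigma(\Phi_u)N\in B^1(\Gamma)\}.
\]
Suppose that \eqref{nsl} has a solution with $u_0=u$. By \eqref{restr}, after shortening the interval we may assume that $T\le T_0$ and $\|U\|_{\E_T}\le r_0$. Then Lemmas \ref{speed}, \ref{K} and \ref{nonlin} show that
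\[
g^\flat=\TT(v,q)N+GN-Kv\in\G_T .
\]
Hence $\sigma(W)N=Jg^\flat\in C([0,T];B^1(\Gamma))$, where $W=Jw^\flat$ is now formed from $u$. As in \eqref{int}, the average $\bar W$ over $(0,T)$ satisfies $L(\bar W-\Phi_u)=w^\flat(T)/T\in H^1$. So $\bar W-\Phi_u\in H^3(\Os)$, and its traction lies in $B^1(\Gamma)$. Thus $u\in\mathcal H_0$.

With the graph norm, $\mathcal H_0$ is a Banach space continuously embedded in $\mathcal H$. By the open mapping theorem, either it is meagre in $\mathcal H$, or it equals $\mathcal H$ with an equivalent norm. In the second case, \eqref{ellB} would give
\[
|\ell(u)|\lesssim\|\sigma(\Phi_u)N\|_{B^1(\Gamma)}\lesssim\|u\|_{H^{1/2}}\qquad\text{for }u\in C_c^\infty(\Os).
\]
This contradicts \eqref{un}. The proof of Theorem \ref{sharp} is complete.

\section{Concluding remarks}

First, the interface is smoother than the solid behind it. Its displacement belongs to $B^2_{2,1}(\Gamma)$, while the trace theorem applied to $w$ gives only $H^s(\Gamma)$ for $s<1$. We do not claim that $\mathrm{Id}+w$ is Lipschitz or injective inside the solid; the linear elastic law does not require it. Nor do we claim that $w_t$ stays in $B^{1/2}_{2,1}$, since a jump of $u_0$ across $\Gamma$ is free to travel into the solid.

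Second, we have assumed smooth boundaries, whereas \cite{CS1} allows boundaries of finite Sobolev class. Our argument uses only finitely many derivatives of the boundary, but we have not tried to minimize their number.

Third, Theorem \ref{sharp} rules out, at $H^{1/2}$, any theory in which the interface depends continuously on the data in $C^1$. It does not rule out weaker solutions for such data, with interfaces that fail to be Lipschitz. Whether these exist remains open.

\end{document}
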